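\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bX}{\mathbf X}
\newcommand{\CG}{\mathcal G}
\newcommand{\CT}{\mathcal T}
\newcommand{\CS}{\mathcal S}
\newcommand{\CX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\CI}{\mathcal I}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Mloc}{\mathbb M^{\rm loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

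\title{Semi-stable reduction of Shimura varieties of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Shimura variety of Hodge type, and for all but finitely many primes $p$, we determine the level structures at $p$ for which inertia acts unipotently on the $\ell$-adic cohomology. They are essentially the parahoric ones. Hence no other level admits a semi-stable model, of whatever origin. We also prove the conjecture of He, Pappas and Rapoport that a local model is determined by its two fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The modular curve has a smooth model over $\Z_p$ when its level is prime to $p$, and a semi-stable model when its level at $p$ is $\Gamma_0(p)$. He, Pappas and Rapoport \cite{HPR} ask for which levels a general Shimura variety behaves in this way, and they distinguish two readings of the question. In the narrow reading, the level is parahoric and the model is that of Kisin and Pappas \cite{KP}. They answer this version by classifying the smooth and the semi-stable local models.

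In the wide reading, the level at $p$ is any compact open subgroup and any model is allowed. For modular curves, this version is decided by the $\ell$-adic cohomology. The corresponding statement for other Shimura varieties is described in \cite{HPR} as out of reach. The main purpose of this paper is to prove it in the case of semi-stable reduction.

Let $(\bG,\bX)$ be a Shimura datum of Hodge type, and let $p$ be a prime such that $G=\bG_{\Q_p}$ is unramified. Let $E$ be the completion of the reflex field at a place over $p$. Choose a maximal torus $T$ in a Borel subgroup of $G$, and let $\mu\in X_*(T)$ be the dominant Hodge cocharacter; it is defined over $E$. Write $G_{\rm sc}=G_1\times G_2$, where $G_1$ is the product of the $\Q_p$-simple factors in which $\mu$ is not central, and let $\rho\colon G_{\rm sc}\to G$ be the natural map. Let $I_1\subset G_1(\Q_p)$ be the Iwahori subgroup of an alcove in the apartment of $T$, and $I_1^+$ its pro-$p$ radical. We set
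\[
I_\mu=\rho(I_1)\cdot N_{E/\Q_p}\big(\mu(O_E^\times)\big).
\]
Up to the center, and up to the factor $G_2$ which $\mu$ does not see, this is an Iwahori subgroup of $G(\Q_p)$. Our first main result is as follows.

\begin{theorem}\label{main1}
Assume that $p\geq7$ and $p\nmid|\pi_1(G_{\rm der})|$. Let $\ell\neq p$. For a compact open subgroup $K\subset G(\Q_p)$, the following are equivalent.
\begin{enumerate}
\item[(a)] The inertia group of $E$ acts unipotently on $H^i_c(\Sh_{KK^p}\otimes\overline E,\Q_\ell)$, for all $i$ and all $K^p$.
\item[(b)] $K$ contains a $G(\Q_p)$-conjugate of $I_\mu$.
\end{enumerate}
If, for one neat $K^p$, the variety $\Sh_{KK^p}$ has a semi-stable model over an unramified extension of $E$, then these conditions hold.
\end{theorem}

Here a semi-stable model is proper, with a horizontal boundary divisor in the non-compact case, cf.\ Definition \ref{defss}. It is not required to carry an abelian scheme or a Hecke action. For $\bG={\rm GSp}_{2g}$, condition (b) says precisely that $K$ is parahoric. Thus, for $p\geq 7$ and in every genus, \emph{a Siegel modular variety with a semi-stable model over $\Z_p$ has parahoric level at $p$.}

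A moderately ramified base change does not help much.

\begin{theorem}\label{main2}
Let $F/E$ be a finite extension with ramification index $e$, and assume $p>6e$. Suppose that $\Sh_{KK^p}$ has a semi-stable model over $O_F$ for one neat $K^p$, or only that {\rm(a)} holds for the inertia group of $F$. Then $K$ contains a conjugate of $\rho(I_1^+)$. If $e=1$, it contains a conjugate of $\rho(I_1)$.
\end{theorem}

The implication (b)$\Rightarrow$(a) is essentially known. Unipotence at Iwahori level goes back to Pappas--Zhu \cite{PZ} and Kisin--Pappas \cite{KP}; see also Daniels--van Hoften--Kim--Zhang \cite{DHKZ}, whose compatibility theorem with the Fargues--Scholze correspondence bounds the ramification from above at every level. The content of our theorems is a bound from below: one has to show that ramified representations really occur, at every level not listed in (b). For certain unitary groups the cohomology is known at all levels, by Harris--Taylor \cite{HT} and Scholze--Shin \cite{SS}. Our argument uses no such description, and no form of the Langlands correspondence.

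We do not address whether the levels in (b) do admit semi-stable models. This is the subject of a conjecture of Rapoport \cite[Conj.~6.2]{R}; see \cite{Ge, YZZ} for positive results. Nor do we determine when inertia acts trivially.

The main tool is a formula for the trace of an element of inertia composed with a Hecke operator at $p$ (Theorem \ref{trace}). It holds at every level and for all odd $p$, provided the Hecke operator is sufficiently contracting. It is a sum over special points with \emph{positive} coefficients. Positivity shows that, under (a), the group $K$ has large intersection with every Borel subgroup (Theorem \ref{borel}). An argument in the Bruhat--Tits building then produces the Iwahori subgroup. Only this last step needs $p\geq 7$, and it fails for $p=5$, cf.\ Remark \ref{five}.

Our last result settles another problem left open in \cite{HPR}, namely Conjecture 2.13 of that paper (in the numbering of the arXiv version). Its proof is independent of the rest.

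\begin{theorem}\label{main3}
Let $(G,\{\mu\},\CG)$ be a local model triple over a $p$-adic field, with reflex field $E$, such that $G$ splits over a tame extension. Let $\mathbb M$ be a flat projective $O_E$-scheme with an action of $\CG_{O_E}$. Assume that its generic fiber is equivariantly isomorphic to the flag variety $X_{\{\mu\}}$, and that its geometric special fiber is equivariantly isomorphic to the reduced $\{\mu\}$-admissible locus. Then $\mathbb M$ is equivariantly isomorphic to the local model $\Mloc$.
\end{theorem}

Ansch\"utz, Gleason, Louren\c co and Richarz \cite{AGLR} characterize the local model by its two fibers \emph{together with} the specialization map between them. We remove the specialization map by means of the non-archimedean Calabi theorem of Yuan and Zhang \cite{YZ}.

\smallskip
The paper is arranged as follows. Section \ref{s:shim} fixes the set-up and passes from semi-stable models to cohomology. The trace formula is proved in Section \ref{s:trace}, and applied to principal series in Section \ref{s:ps}. Section \ref{s:group} contains the group theory and the proof of Theorem \ref{main2}. Theorem \ref{main1} is proved in Section \ref{s:conv}, and Theorem \ref{main3} in Section \ref{s:LM}.

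\smallskip
\noindent{\bf Notation:} We write $k=\overline\F_p$, $\breve\Z_p=W(k)$ and $\breve\Q_p=W(k)[1/p]$. Let $\overline F$ be an algebraic closure of $\breve\Q_p$, with ring of integers $\overline O$ and completion $C$, and let $\CI=\Gal(\overline F/\breve\Q_p)$. We fix an embedding $\overline\Q\to\overline F$ inducing the chosen place. As $G$ is unramified, so is $E$, and $\CI$ is its inertia group. Cohomology is geometric, with coefficients in $\overline\Q_\ell$. Traces on $H^*_c$ are alternating sums. All groups $K^p$ are neat.

\section{Shimura varieties}\label{s:shim}

In Sections \ref{s:shim}--\ref{s:conv}, the datum $(\bG,\bX)$ is of Hodge type, $p$ is odd and $G$ is unramified.

\subsection{Groups}
Let $B=TU$ be the chosen Borel subgroup, and $T_s$ the maximal split subtorus of $T$. Let $\CG$ be a reductive model of $G$ over $\Z_p$ in which $T$ extends to a torus $\CT$. Set $K_0=\CG(\Z_p)$ and $T_0=\CT(\Z_p)$, with principal congruence subgroups $K(n)$ and $T(n)$. Haar measure gives $K_0$ volume $1$. Every element of $T(\Q_p)$ lies in $\lambda(p)T_0$ for a unique $\lambda\in X_*(T_s)$. We write $\CT_1\subset\CG_1$ for the corresponding objects for $G_1$, and take $I_1\subset\CG_1(\Z_p)$.

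Let $\{\mu\}\subset X_*(T)$ be the orbit of $\mu$ under the absolute Weyl group. If $L/\Q_p$ is a finite unramified extension splitting $T$, and $\nu\in X_*(T)$, we set
\[
r_\nu\colon\ \CI\longrightarrow O_L^\times\xrightarrow{\ \nu\ }\CT(O_L)\xrightarrow{N_{L/\Q_p}}T_0 .
\]
The first arrow is the surjection of local class field theory, with its sign chosen so that \eqref{recip} below holds. Then $r_\nu$ does not depend on $L$, and $I_\mu=\rho(I_1)r_\mu(\CI)$.

\subsection{The tower at $p$}\label{ss:tower}
By Zarhin's trick there is a symplectic embedding $\bG\subset{\rm GSp}(V)$ and a self-dual lattice $V_\Z$ such that $\CG$ is a closed subgroup of ${\rm GL}(V_{\Z_p})$. Then $\CG$ is the stabilizer of a family of tensors, cf.\ \cite{Ki}. Fix a neat $K^p_1$ which preserves $V_\Z\otimes\widehat\Z^p$. For $N\geq3$ prime to $p$, let $K^p(N)$ be the kernel of its action on $V_\Z/N$. Set
\[
Y=\varprojlim\nolimits_K\Sh_{KK^p(N)}\otimes\breve\Q_p ,\qquad H^i_c(Y)=\varinjlim\nolimits_K H^i_c(Y/K).
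\]
The group $G(\Q_p)\times K_1^p$ acts on $Y$ on the right. A geometric point $z$ of $Y$ gives a principally polarized abelian variety $A_z$ with a level $N$ structure and an isomorphism $V_{\Z_p}\simeq T_pA_z$. For $(g,g^p)\in G(\Q_p)\times K_1^p$ there is a $p$-power quasi-isogeny
\begin{equation}\label{iota}
\iota\colon A_{zgg^p}\longrightarrow A_z .
\end{equation}
It respects the polarizations up to a power of $p$, and induces $g$ on $V_{\Q_p}$ and $g^p$ on $V_\Z/N$.

Let $\CS^*$ be the normalization in $Y/K_0$ of the minimal compactification \cite{FC} of the Siegel moduli scheme of level $N$ over $\breve\Z_p$. It is proper and flat, and its generic fiber is the Baily--Borel compactification. The preimage $\CS\subset\CS^*$ of the moduli scheme is smooth over $\breve\Z_p$, by Kisin \cite{Ki}.

Suppose that $z=[h,a]\in Y(\overline F)$ is fixed by $(t,g^p)$, with $t\in T(\Q_p)$ regular. Then $h$ is fixed by an element of $\bG(\Q)$ whose image in $G(\Q_p)$ is $a_pta_p^{-1}$. Its connected centralizer is a torus, so $z$ is a special point. The reciprocity law \cite{De} gives
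\begin{equation}\label{recip}
\tau(z)=z\cdot r_\nu(\tau)\quad(\tau\in\CI),\qquad\text{where } \nu=a_p^{-1}\mu_ha_p\in\{\mu\}.
\end{equation}

\subsection{Semi-stable models}

\begin{definition}\label{defss}
Let $F/E$ be finite, with uniformizer $\pi$. A \emph{semi-stable model} of a smooth $F$-variety $X$ is a proper $O_F$-scheme $\CX$ with a divisor $\mathcal D$ and an isomorphism $X\simeq\CX_F\setminus\mathcal D_F$, such that, \'etale locally, $\CX$ is smooth over $O_F[x_1,\dots,x_s]/(x_1\cdots x_r-\pi)$ and $\mathcal D$ is given by $x_{r+1}\cdots x_s=0$.
\end{definition}

We use the following theorem of Lan and Stroh \cite[Cor.~4.6]{LS}. For the integral models of $\Sh_{KK^p}$ obtained by normalizing a Siegel moduli scheme, the cohomology of the generic fiber, with or without supports, equals the cohomology of the nearby cycles. By \cite[\S3.5]{Hu}, it follows that $\Sh_{KK^p}$ has the same cohomology as the quasi-compact open subspace of its adic space over which the abelian variety has good reduction.

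\begin{lemma}\label{ssunip}
If $\Sh_{KK^p}\otimes F$ has a semi-stable model for one $K^p$, then the inertia group of $F$ acts unipotently on $H^i_c(\Sh_{KK'^p})$ for all $i$ and all $K'^p$.
\end{lemma}

\begin{proof}
Let $\CX$ be a semi-stable model of $X=\Sh_{KK^p}\otimes F$. The prime-to-$p$ tower is a $K^p$-torsor over $X$, and $K^p$ acts faithfully on the prime-to-$p$ Tate module of an abelian scheme $A$ over $X$. By neatness, the inertia group along any component of $\mathcal D$ or of the special fiber acts unipotently on this module, hence tamely. Let $\CX^\circ\subset\CX$ be the complement of those components along which it acts non-trivially. These include all components of $\mathcal D$, since $A$ degenerates there. By purity of the branch locus, the torsor extends to $\CX^\circ$.

A closed point $x\in X$ has good reduction if and only if it specializes into $\CX^\circ$. Indeed, one direction is the criterion of N\'eron--Ogg--Shafarevich. Suppose that $x$ specializes to $y\notin\CX^\circ$. By Abhyankar's lemma, the local monodromy at $y$ factors through an extension of $\Gal(k/\kappa(y))$ by a power of $\widehat\Z^p(1)$. This subgroup acts unipotently and non-trivially on some $V_qA$. Hence all Frobenius lifts have the same eigenvalues on $V_qA$, and two of these have ratio $|\kappa(y)|$. By Weil's theorem, $A_x$ has bad reduction.

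Thus, for $K'^p\subset K^p$, the good reduction locus of $\Sh_{KK'^p}\otimes F$ is the generic fiber of the completion of a finite \'etale cover of $\CX^\circ$. Inertia acts unipotently on the nearby cycles of a semi-stable scheme \cite{RZ1}, hence on $H^i(\Sh_{KK'^p})$. We conclude by Poincar\'e duality. For general $K'^p$, pass to $K'^p\cap K^p$.
\end{proof}

\section{A trace formula for inertia}\label{s:trace}

\subsection{Statement of the result}
For $\lambda\in X_*(T_s)$, let $\|\lambda\|^2$ be the sum of the squares of its weights on $V$. This is a positive definite quadratic form. In this section we fix $\gamma\in\bG(\Q)$ such that:
\begin{enumerate}
\item[(i)] the image $\gamma^p$ of $\gamma$ in $\bG(\A_f^p)$ lies in $K_1^p$;
\item[(ii)] in $G(\Q_p)$ we have $\gamma\in\lambda(p)T_0$, with $\lambda\in X_*(T_s)$ strictly dominant;
\item[(iii)] for some prime $q\neq p$, no proper parabolic subgroup of $\bG_{\Q_q}$ contains $\gamma$.
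\end{enumerate}
Note that the centralizer of $\lambda$ in $\CG$ is $\CT$. Let $\Sigma$ be the set of pairs $(z,t)\in Y(\overline F)\times\lambda(p)T_0$ with $z\,t\gamma^p=z$. By \eqref{recip}, each such pair gives a homomorphism $r_z\colon\CI\to T_0$ with $\tau(z)=z\,r_z(\tau)$.

\begin{theorem}\label{trace}
Let $\Omega$ be the union of $K_0\lambda(p)K_0$ and of finitely many double cosets $K_0\lambda'(p)K_0$ with $\|\lambda'\|<\|\lambda\|$. Let $N$ be sufficiently divisible. Then there are finitely many $(z_i,t_i)\in\Sigma$ and integers $m_i>0$ such that, for all $\tau\in\CI$ and all $f\in C^\infty_c(\Omega)$,
\[
\Tr\big(\tau\times f\times\gamma^p\mid H^*_c(Y)\big)=\sum_i m_i\int_{K_0}f\big(\kappa\, t_i\,r_{z_i}(\tau)\,\kappa^{-1}\big)\,d\kappa .
\]
Each $t_i$ has the same characteristic polynomial on $V$ as $\gamma$. For every $(z,t)\in\Sigma$, there is an $i$ with $r_z=r_{z_i}$.
\end{theorem}

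The local terms of the Lefschetz--Verdier formula are distributions in $f$. We do not compute them directly. We show instead that each is supported on one $K_0$-conjugacy class, so that it is determined by its total mass, which can be read off at hyperspecial level. The device of killing local terms by blowing up the special fiber goes back to Fujiwara \cite{Fu}.

\subsection{Breuil--Kisin--Fargues modules}
By Imai--Kato--Youcis \cite{IKY}, there is an exact tensor functor from representations of $\CG$ to prismatic $F$-crystals on the $p$-adic completion of $\CS$, whose \'etale realization is given by the $K_0$-torsor $Y$. As \'etale realization is fully faithful, its value on $V_{\Z_p}$ is dual to the first prismatic cohomology of the abelian scheme. We need the following consequences.

Let $O$ be a $p$-adically complete valuation ring over $\breve\Z_p$, of characteristic $0$ or $p$, with algebraically closed fraction field and residue field $k$. Let $R=O^\flat$, and let $\xi$ generate the kernel of $W(R)\to O$. The ring $W(R)$ is a strictly henselian local domain, and $\xi$ is a prime element.
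\begin{enumerate}
\item[(M1)] A point $y\in\CS(O)$ gives a finite free $W(R)$-module $M_y$, an isomorphism $\varphi\colon\varphi^*M_y[1/\xi]\simeq M_y[1/\xi]$, and $\varphi$-invariant tensors. There exist isomorphisms $V_{\Z_p}\otimes W(R)\simeq M_y$ matching the tensors; we call them \emph{frames}. These data commute with base change in $O$, in particular with $O\to k$.
\item[(M2)] $(M_y[1/p],\varphi)$ is functorial for quasi-isogenies of $A_y$.
\item[(M3)] If $C'={\rm Frac}\,O$ has characteristic $0$, a point $z\in Y(C')$ over $y$ gives an identification $M_y\otimes W(C'^\flat)=V_{\Z_p}\otimes W(C'^\flat)$ which matches the tensors and takes $\varphi$ to $1\otimes\varphi$. Under these identifications, \eqref{iota} induces $g\otimes 1$.
\end{enumerate}
In (M3), divisibility by a power of $p$ in $W(R)$ can be tested in $W(C'^\flat)$.

The next lemma is a form of Katz's Newton--Hodge decomposition \cite{Ka}.

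\begin{lemma}\label{slope}
Let $\theta$ be a $k$-automorphism of $R$, let $M$ be a finite free $W(R)$-module, and let $u$ be a $\theta$-linear automorphism of $M[1/p]$. Let $\delta$ be the induced linear automorphism of $M\otimes_{W(R)}\breve\Q_p$. Assume that the valuations $a_1\leq\dots\leq a_n$ of its eigenvalues are integers, and that $\wedge^ru$ is divisible by $p^{a_1+\dots+a_r}$ for all $r$. Then there is a unique grading $M=\bigoplus_aM_a$ such that $p^{-a}u$ is a bijection of $M_a$.
\end{lemma}

\begin{proof}
We may assume $a_1=\dots=a_r=0<a_{r+1}$. Modulo $p$, every power of $u$ has an invertible $r\times r$ minor, as one sees over $k$, and all its larger minors vanish. Hence the images, resp.\ kernels, of these powers are direct summands of rank $r$, resp.\ $n-r$, and so do not depend on the exponent. Thus $M/p$ is the direct sum of a part on which $u$ is bijective and a part on which it is nilpotent. This property is stable under extensions, so it holds for all $M/p^m$. In the limit we get $M=M_0\oplus M'$. Looking at $\wedge^rM_0\otimes\wedge^jM'$, we see that $M'$ satisfies the hypothesis, and we use induction.

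A linear map $M_a\to M_b$ commuting with $u$ is divisible by all powers of $p$ if $a\neq b$, and so vanishes. This gives uniqueness.
\end{proof}

The last argument also shows that $u$-invariant tensors have degree $0$, and that a Frobenius commuting with $u$ preserves the grading.

\subsection{Fixed points in the special fiber}
Let $K_0\lambda'(p)K_0\subset\Omega$, with $\lambda'$ dominant. Let $\CC\subset\CS^*\times\CS^*$ be the closure of the set of pairs $(zg\gamma^p,z)$ with $g\in K_0\lambda'(p)K_0$. Let $\Fix\subset\CS^*_k$ be the reduced intersection of $\CC_k$ with the diagonal. By flatness of $\CC$, each $x\in\Fix(k)$ is the common specialization of $z$ and $zg\gamma^p$, for some such $g$ and some $z\in Y(\overline F)$.

\begin{lemma}\label{fix}
For $N$ sufficiently divisible, the following hold.
\begin{enumerate}
\item[(a)] $\Fix\subset\CS_k$.
\item[(b)] For $x\in\Fix(k)$, the reduction $\delta_x$ of \eqref{iota} depends only on $x$, and has the same characteristic polynomial as $\gamma$. The $\delta_x$ come from one quasi-endomorphism $\delta$ of the abelian scheme over $\Fix$.
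\item[(c)] If $\lambda'\neq\lambda$, then $\Fix$ is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathcal W$ be the set of images of the elements $\mathfrak n\in{\rm Lie}\,\bG_{\Q_q}$ with $\mathfrak n\neq0$ and $\mathfrak n^2=0$ on $V$. By Jacobson--Morozov, the stabilizer of such a subspace is a proper parabolic subgroup. As there are finitely many nilpotent orbits, $\mathcal W$ is compact. By (iii), $\gamma$ has no fixed point in $\mathcal W$. Hence, for $n$ large, it fixes the reduction modulo $q^n$ of no member of $\mathcal W$.

Let $q^n\mid N$, and suppose that $x$ lies in the boundary. Then $A_z$ has bad semi-abelian reduction. The $q$-adic Tate module of its toric part is the image of the monodromy operator, so it gives some $V'\in\mathcal W$. The point $zg\gamma^p$ gives $\gamma^{-1}V'$. But the toric part of $V_\Z/N$ is determined by the boundary stratum which contains $x$, cf.\ \cite[IV.6, V.2]{FC}. This is a contradiction.

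(b) There are integers $a,c$, depending only on $\lambda'$, such that $p^a\delta_x$ is an endomorphism and $\delta_x\delta_x^\dagger=p^c$. This leaves finitely many possibilities for the characteristic polynomial, independently of $N$. Since $\delta_x$ acts as $\gamma$ on $A_x[N]$, this polynomial is congruent to that of $\gamma$ modulo $N$, hence equal to it for large $N$. If $\delta'$ has the same three properties, then $p^a(\delta_x-\delta')/N$ is an endomorphism of Rosati norm $O(1/N)$, so it vanishes for large $N$. The scheme of quasi-endomorphisms with these properties is finite and unramified over $\CS$, and is therefore a closed subscheme. It contains $\Fix$.

(c) Let $a'_1\leq\dots\leq a'_n$ be the weights of $\lambda'$. By (M3) and specialization, $\wedge^r\delta_x$ is divisible on $M_x$ by $p^{a'_1+\dots+a'_r}$, exactly so for $r=n$. By (b), the valuations of the eigenvalues of $\delta_x$ are the weights of $\lambda$. Hence these are majorized by the $a'_i$, and $\|\lambda\|\leq\|\lambda'\|$.
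\end{proof}

From now on $N$ is as in the lemma and $\lambda'=\lambda$. Note that $\delta_x$ preserves the tensors of $M_x$, again by (M3) and specialization.

We say that $x\in\Fix(k)$ has \emph{type} $(d,\nu)\in\lambda(p)\CT(\breve\Z_p)\times X_*(T)$ if $M_x$ has a frame in which $\delta_x=d$ and the matrix of $\varphi$ lies in $\nu(p)\CT(\breve\Z_p)$. Such a frame takes $\lambda$ to the slope grading of $\delta_x$, so it is unique up to $\CT(\breve\Z_p)$. Hence $x$ has at most one type.

\begin{lemma}\label{type}
If $x$ has type $(d,\nu)$, then so does every closed point of the connected component of $\Fix$ through $x$.
\end{lemma}

\begin{proof}
It suffices to compare two points $x,x'$ of a smooth connected curve mapping to $\Fix$. Let $\mathbb K$ be an algebraic closure of its function field, and $R,R'\subset\mathbb K$ valuation rings centered at $x,x'$. At all closed points, $\delta$ preserves the tensors and satisfies the divisibilities of Lemma \ref{slope}. So it does over $R$ and $R'$. The lemma, with $\theta=1$, gives gradings over $W(R)$ and $W(R')$ which agree over $W(\mathbb K)$. In any frame they are cocharacters of $\CG$. They are conjugate to $\lambda$ at $x$, hence everywhere.

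Choose frames over $W(R)$ and $W(R')$ in which they equal $\lambda$. Then $\delta$ and $\varphi$ are given by points of $T$, and the two frames differ by an element of $\CT(W(\mathbb K))$. So they give the same $\nu$ and the same element $\delta\in T(W(\mathbb K)[1/p])$. This element has algebraic eigenvalues, so it lies in $T(\breve\Q_p)$ and equals both of its specializations.
\end{proof}

\subsection{Twisted fixed points}
Let $\tau\in\CI$ and $g\in K_0\lambda(p)K_0$. A \emph{twisted fixed point} of $(\tau,g)$ consists of a complete algebraically closed extension $C'/C$, an open bounded valuation subring $O\supset O_C$ of $C'$ with residue field $k$, an automorphism $\theta$ of $(C',O)$ extending $\tau$, and a point $z\in Y(C')$ such that
\[
\theta(z)=z\,g\gamma^p .
\]
The ring $O$ may have rank $>1$. The point $z$ gives an $O$-point of $\CS^*$, whose closed point $x$ lies in $\Fix$. By Lemma \ref{fix} it is an $O$-point $y$ of $\CS$.

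\begin{proposition}\label{twisted}
Suppose that $(\tau,g)$ has a twisted fixed point which specializes into the connected component $\beta$ of $\Fix$. Then $g$ is $K_0$-conjugate to an element of $\lambda(p)T_0$ which depends only on $\beta$ and $\tau$.
\end{proposition}

\begin{proof}
The quasi-isogeny \eqref{iota} goes from $\theta^*A_z$ to $A_z$. It induces a $\theta$-linear automorphism $u$ of $M_y[1/p]$ which commutes with $\varphi$ and specializes to $\delta_x$. Over $W(C'^\flat)$ we have $u=g\otimes\theta$. Hence $u$ preserves the tensors and, by Lemma \ref{fix}(b), satisfies the hypothesis of Lemma \ref{slope}.

The resulting grading is $\varphi$-stable. So over $W(C'^\flat)$ it comes from a cocharacter $\lambda_g$ of $\CG$ over $\Z_p$, and $\lambda_g(p)^{-1}g$ is an element of $K_0$ centralizing $\lambda_g$. Replacing $(z,g)$ by $(z\kappa,\kappa^{-1}g\kappa)$ with $\kappa\in K_0$, we may assume that $\lambda_g$ is a dominant cocharacter of $T_s$. The Cartan decomposition gives $\lambda_g=\lambda$, so $g\in\lambda(p)T_0$.

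Choose a frame of $M_y$ in which the grading is $\lambda$. In this frame the Frobenius is $b\varphi$ and $u=v\theta$, with $b\in\CT(W(R)[1/\xi])$ and $v\in\lambda(p)\CT(W(R))$. We take for $\xi$ a fixed element of $W(O_C^\flat)$. Since $\xi$ is prime, $b\in\nu(\xi)\CT(W(R))$ for some $\nu\in X_*(T)$. The Lang map of $\CT(W(R))$ is surjective, so we may adjust the frame to get $b=\nu(\xi)$.

The identification (M3) differs from the frame by some $\epsilon\in\CT(W(C'^\flat))$, and
\[
\nu(\xi)\,\varphi(\epsilon)=\epsilon,\qquad v\,\theta(\epsilon)=\epsilon\,g .
\]
The first equation has a solution in $\CT(W(C^\flat))$, and its solutions form one orbit under $T_0$. Hence $\epsilon\in\CT(W(C^\flat))$, and $c(\nu,\tau)=\epsilon\,\tau(\epsilon)^{-1}$ depends only on $\nu$ and $\tau$. The second equation reads $v=g\,c(\nu,\tau)$. In particular $c(\nu,\tau)$ lies in $\CT(W(R))\cap\CT(W(C^\flat))=\CT(W(O_C^\flat))$. Let $\bar c(\nu,\tau)$ be its image in $\CT(\breve\Z_p)$.

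Specializing along $R\to k$, we find that $x$ has type $(g\,\bar c(\nu,\tau),\nu)$. By Lemma \ref{type}, this type depends only on $\beta$. Together with $\tau$, it determines $g$.
\end{proof}

\subsection{Local terms}
Let $j$ be the inclusion of $Y/K_0$ into the generic fiber of $\CS^*$. For $K=K(n)$, let $\mathcal L_K$ be the direct image of $\overline\Q_\ell$ under $Y/K\to Y/K_0$. Its stalks consist of the $K$-invariant functions $\phi$ on the fibers of $Y$. For a $K$-bi-invariant function $f$ on $K_0\lambda(p)K_0$, the formula
\[
\phi\longmapsto\Big(z\mapsto\int f(g)\,\phi(zg\gamma^p)\,dg\Big)
\]
defines a cohomological correspondence on $j_!\mathcal L_K$, supported on the generic fiber of $\CC$. Specializing it, and composing with $\tau$, we get a cohomological correspondence on $R\Psi j_!\mathcal L_K$ supported on $\CC_k$. Let $D_{\beta,\tau}(f)$ be its local term at the component $\beta$ of $\Fix$. The Lefschetz--Verdier formula \cite[Cor.~1.2.6]{Va} gives
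\begin{equation}\label{LV}
\Tr\big(\tau\times f\times\gamma^p\mid H^*_c(Y)\big)=\sum\nolimits_\beta D_{\beta,\tau}(f).
\end{equation}

If we shrink $K$, the correspondence is extended by zero from a direct summand, so $D_{\beta,\tau}(f)$ does not change. Thus $D_{\beta,\tau}$ is a distribution on $K_0\lambda(p)K_0$. It is invariant under conjugation by $K_0$, because $K_0$ acts on $\mathcal L_K$ by automorphisms.

\begin{proposition}\label{support}
If $g$ lies in the support of $D_{\beta,\tau}$, then $(\tau,g)$ has a twisted fixed point which specializes into $\beta$.
\end{proposition}

\begin{proof}
By a model of level $K$ we mean a proper flat $\overline O$-scheme $\CX$ over $\CS^*$ whose generic fiber is the Baily--Borel compactification of $(Y/K)_{\overline F}$. Let $\mathfrak X$ be the inverse limit of the special fibers $\CX_k$, over all levels and models. It is a spectral space, and the projections $\mathfrak X\to\CX_k$ are closed and surjective. At a fixed level, the limit is the adic space over $C$ of the compactification, and its residue fields are those of the corresponding valuation rings. So a closed point of $\mathfrak X$ gives a valued field with residue field $k$.

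The automorphism $\Theta=g\gamma^p\times{\rm Spec}(\tau)$ of the scheme $Y_{\overline F}$ extends to the tower of compactifications and acts on $\mathfrak X$. Suppose that it fixes a closed point lying over $\beta$. It then acts on the valued field of this point. Extend this action to an automorphism $\theta$ of a completed algebraic closure, preserving a chosen extension of the valuation. We obtain a twisted fixed point as required.

Suppose, then, that $\Theta$ fixes no closed point over $\beta$. For a model $\CX$ of level $K$, choose a model $\mathcal Z$ of level $K\cap gKg^{-1}$ on which $\Theta$ and the projection extend to morphisms $c_1,c_2\colon\mathcal Z\to\CX$. The first is only $\tau$-linear over $\overline O$, but both are $k$-linear on the special fiber. Let $\Phi_\CX\subset\mathfrak X$ be the preimage of the part over $\beta$ of their equalizer in $\mathcal Z_k$. These closed sets do not depend on $\mathcal Z$, and form a decreasing system. A closed point of their intersection would be fixed by $\Theta$. So the intersection is empty, and by quasi-compactness some $\Phi_\CX$ is empty. We may assume that its level is $K=K(n)$.

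Nearby cycles commute with proper direct images, and $\tau$ acts on them by transport of structure. Hence the correspondence which defines $D_{\beta,\tau}(1_{KgK})$ is, up to a volume factor, the direct image of a cohomological correspondence on $\CX_k$ supported on $(c_1,c_2)\colon\mathcal Z_k\to\CX_k\times\CX_k$. The latter has no fixed point over $\beta$. Local terms commute with proper direct images \cite[Prop.~1.2.5]{Va}, so $D_{\beta,\tau}(1_{KgK})=0$.

The set $\Phi_\CX$ does not change if $g$ is replaced by $g'\in gK$. Using models dominating $\CX$, we get in the same way $D_{\beta,\tau}(1_{K(m)g'K(m)})=0$ for all $m\geq n$. Every element of $KgK$ is $K$-conjugate to such a $g'$. Hence $D_{\beta,\tau}$ vanishes on $KgK$, and $g$ is not in its support.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
The double cosets with $\lambda'\neq\lambda$ contribute zero to the right side. They contribute zero to the left side by Lemma \ref{fix}(c) and the Lefschetz--Verdier formula. So we may use \eqref{LV}.

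By Propositions \ref{twisted} and \ref{support}, $D_{\beta,\tau}$ is supported on at most one $K_0$-conjugacy class. Being invariant, it is $m_\beta$ times the invariant probability measure of this class, where $m_\beta=D_{\beta,\tau}(1_{K_0\lambda(p)K_0})$. This mass can be computed with $K=K_0$. Since $\CS$ is smooth, the nearby cycles near $\beta$ are then constant, with trivial action of $\CI$. So $m_\beta$ does not depend on $\tau$.

Take $\tau=1$. By Proposition \ref{twisted}, every fixed point of the Hecke correspondence on $Y/K_0$ comes from an element of $\Sigma$. These points are special, hence countable in number, hence isolated. Local terms commute with specialization \cite[Prop.~1.7.1]{Fu}. So $m_\beta$ is the sum of the intersection multiplicities of the fixed points which specialize into $\beta$. Thus $m_\beta\geq0$, and $m_\beta>0$ exactly when some $(z,t)\in\Sigma$ specializes into $\beta$.

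For such a pair, $t$ has the characteristic polynomial of $\gamma$ by Lemma \ref{fix}(b). Moreover $\tau(z)=z\,t\,r_z(\tau)\gamma^p$, so $z$ is a twisted fixed point of $(\tau,t\,r_z(\tau))$. Hence $D_{\beta,\tau}$ is carried by the class of $t\,r_z(\tau)$. Distinct elements of $\lambda(p)T_0$ are not conjugate, so $t$ and $r_z$ depend only on $\beta$. The theorem follows.
\end{proof}

\section{Principal series}\label{s:ps}

\begin{theorem}\label{borel}
Let $K\subset G(\Q_p)$ be compact open, and let $\tau\in\CI$ act unipotently on $H^i_c(\Sh_{KK^p})$ for all $i$ and $K^p$. Then, for every $g\in G(\Q_p)$, the image of $B(\Q_p)\cap gKg^{-1}$ in $T(\Q_p)$ contains $r_\nu(\tau)$ for all $\nu\in\{\mu\}$.
\end{theorem}

\begin{proof}
The image is an open subgroup of $T_0$. Let $\chi$ be a character of $T_0$ which is trivial on it, and on $T(n)$ with $n\geq 1$. We must show that $\chi(r_\nu(\tau))=1$.

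\smallskip
\noindent\emph{Step 1: a global torus.} We use the standard construction of generic tori. Let $\mathbf F/\Q$ be a finite Galois extension which splits $\bG$. For each conjugacy class of the Weyl group, choose a new prime which splits in $\mathbf F$, and an unramified maximal torus of that class at this prime. By weak approximation there is a maximal torus $\bT\subset\bG$ which is conjugate to these tori at these primes, is conjugate to $T$ at $p$, and through which some $h\in\bX$ factors. After conjugating our local data, we may assume $\bT_{\Q_p}=T$. At the prime $q$ attached to the Coxeter class, $\bT$ is elliptic.

The image of $\Gal(\overline\Q/\mathbf F)$ in the Weyl group of $\bT$ meets every conjugacy class, so it is the whole group. Hence $\nu=\sigma\mu_h$ for some $\sigma\in\Gal(\overline\Q/\mathbf F)$. The point $z=\sigma[h,1]$ is fixed by $\bT(\Q)$. The reciprocity law for $[h,1]$, applied to $\sigma^{-1}\CI\sigma$, shows that $\CI$ acts on $z$ through $r_\nu$.

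\smallskip
\noindent\emph{Step 2: a vanishing trace.} For every character $\psi$ of $T(\Q_p)$ extending $\chi$, the unnormalized induction ${\rm Ind}_B^G\psi$ has a non-zero $K$-fixed vector, supported on $BgK$. It is irreducible for $\psi$ outside a proper Zariski closed subset \cite[VI.8.5]{Re}. So there is an element
\[
\omega=\sum\nolimits_jc_j\,[\lambda_j(p)]\neq0
\]
of the group algebra of $T(\Q_p)$, with distinct $\lambda_j\in X_*(T_s)$ and $c_j\neq0$, such that $\psi(\omega)=0$ whenever ${\rm Ind}_B^G\psi$ is reducible.

For any $N$, write $H^i_c(Y)=H'\oplus H''$, where $H'$ is the generalized $1$-eigenspace of $\tau$ and $H''$ is the sum of the other generalized eigenspaces. Both are admissible representations of $G(\Q_p)$, and $(H'')^K=0$ by hypothesis. Suppose that an extension $\psi$ of $\chi$ occurs in the Jacquet module $H''_U$. Then some irreducible subquotient of $H''$ embeds in ${\rm Ind}_B^G\psi$. It has no $K$-fixed vector, so ${\rm Ind}_B^G\psi$ is reducible and $\psi(\omega)=0$. Thus $\omega e_\chi$ is nilpotent on $H''_U$, where $e_\chi$ is the projector to the finite-dimensional $\chi$-part. On the $\chi$-part of $H'_U$, the operator $\tau-1$ is nilpotent. Therefore
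\begin{equation}\label{vanish}
\Tr\big((\tau-1)\times t\,\omega e_\chi\times g^p\mid H^*_c(Y)_U\big)=0\qquad(t\in T(\Q_p),\ g^p\in K_1^p).
\end{equation}

\smallskip
\noindent\emph{Step 3: the choice of $\gamma$.} By finiteness of the class number of $\bT$, the image of $\bT(\Q)\cap K_1^p$ in $T(\Q_p)/T_0=X_*(T_s)$ has finite index. Choose $\gamma_0\in\bT(\Q)\cap K^p_1$ whose image $\lambda_0$ is strictly dominant and has distinct scalar products with the $\lambda_j$. After translating $\omega$ and renumbering, $\lambda_1=0$ and $(\lambda_0,\lambda_j)<0$ for $j>1$.

Let $\gamma=\gamma_0^m$ and $\lambda=m\lambda_0$, with $m$ sufficiently divisible. Then $\gamma\in\lambda(p)T(n)$, all $\lambda+\lambda_j$ are strictly dominant, and $\|\lambda+\lambda_j\|<\|\lambda\|$ for $j>1$. The element $\gamma$ is regular, and elliptic at $q$, so it satisfies (i)--(iii). Apply Theorem \ref{trace} with $\Omega=\bigcup_jK_0(\lambda+\lambda_j)(p)K_0$.

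The eigenvalues of $\gamma$ on $V$, hence those of the $t_i$, lie in $p^\Z(1+p^n\breve\Z_p)$. The weights of $V$ generate $X^*(T)$, so $t_i\in\gamma T(n)$ for all $i$. By Step 1 we have $(z,\gamma)\in\Sigma$, so $r_{z_i}=r_\nu$ for some $i$.

\smallskip
\noindent\emph{Step 4: positivity.} For $t\in T(\Q_p)$ with strictly dominant valuation, let $f_t$ be the characteristic function of $K(n)tK(n)$ divided by its volume. We recall two facts from Casselman \cite{Ca}. First, for admissible $H$, the surjection $H^{K(n)}\to H_U^{T(n)}$ intertwines $f_t$ with $t$, and $f_t$ is nilpotent on its kernel. Second, every element of $K(n)tK(n)$ is $K(n)$-conjugate to an element of $tT(n)$.

By the second fact, for $t,t'\in\lambda(p)T_0$ and $\kappa\in K_0$, we have $\kappa t'\kappa^{-1}\in K(n)tK(n)$ if and only if $t'\in tT(n)$ and $\kappa\in K(n)T_0$. Now take
\[
f=\sum_j\ \sum_{s\in T_0/T(n)}c_j\,\chi(s)^{-1}f_{\gamma\lambda_j(p)s}.
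\]
By the first fact and \eqref{vanish}, the left side in Theorem \ref{trace} takes the same value at $\tau$ and at $1$. On the right side only $j=1$ contributes. After cancelling a non-zero constant, we get
\[
\sum\nolimits_im_i\,\chi\big(r_{z_i}(\tau)\big)^{-1}=\sum\nolimits_im_i .
\]
The $m_i$ are positive and the values of $\chi$ are roots of unity. Hence $\chi(r_{z_i}(\tau))=1$ for all $i$.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s:group}

Throughout this section $e\geq1$ and $p>6e$.

\subsection{A finite torus}
Let $\Lambda\subset X_*(T)$ be the subgroup generated by the Galois conjugates of the elements of $\{\mu\}$. It is orthogonal to the roots of $G_2$. For each root $\alpha$ of $G_1$ there is $\nu\in\{\mu\}$ with $\langle\alpha,\nu\rangle=\pm1$, so $\Lambda$ contains $\alpha^\vee=\pm(\nu-s_\alpha\nu)$.

Let $\CT_\Lambda$ be the torus over $\Z_p$ with cocharacter group $\Lambda$. Let $\Delta\subset T_0$ be the group of $e$-th powers in the image of $\CT_\Lambda(\F_p)$, lifted by Teichm\"uller representatives. It centralizes $G_2$, is stable under the relative Weyl group, and contains the $e$-th powers in $\rho(\CT_1(\F_p))$.

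\begin{lemma}\label{roots}
The absolute roots of $G_1$ restrict to pairwise distinct characters of $\Delta$, each of order at least $6$.
\end{lemma}

\begin{proof}
For $\psi\in\Lambda^\vee$, let $|\psi|$ be the maximum of $|\langle\psi,\nu\rangle|$ over the above generators $\nu$ of $\Lambda$. This is an integer-valued norm, invariant under Frobenius $\sigma$. If $\psi$ is trivial on the $e$-th powers in $\CT_\Lambda(\F_p)$, then $e\psi=(p-\sigma)\psi'$ with $\psi'\in\Lambda^\vee$. For $\psi\neq0$ this gives $e|\psi|\geq p-1\geq6e$. Since $\mu$ is minuscule, the roots of $G_1$ have norm $1$. Apply this to their differences and multiples.
\end{proof}

\subsection{Groups of rank one}

\begin{lemma}\label{rankone}
Let $q\geq 7$ be a power of $p$, and let $\overline G$ be ${\rm PGL}_2(\F_q)$, resp.\ ${\rm PSU}_3(\F_q)$, acting on the set $\mathcal P$ of its Borel subgroups. Let $\overline\Delta$ be a subgroup of the diagonal torus of order $\geq6$, resp.\ $>2(q+1)$. Let $L\subset\overline G$ be a subgroup in which the stabilizer of every point of $\mathcal P$ contains a conjugate of $\overline\Delta$. Then $L$ contains a Sylow $p$-subgroup of $\overline G$.
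\end{lemma}

\begin{proof}
The group $\overline\Delta$ is cyclic and has exactly two fixed points in $\mathcal P$. Suppose first that $L$ fixes a point $\infty$. Then $L=L_u\rtimes L_s$, with $L_u$ unipotent and $L_s$ a subgroup of a torus, fixing a second point $0$. Every conjugate of $\overline\Delta$ in $L$ is $L_u$-conjugate to a subgroup of $L_s$. Hence $L_u\cdot0=\mathcal P\setminus\{\infty\}$, and $L_u$ is a Sylow subgroup. So assume that $L$ fixes no point of $\mathcal P$.

For ${\rm PGL}_2$ we use Dickson's list \cite[II.8.27]{Hup}: $L$ is cyclic, dihedral, $A_4$, $S_4$, $A_5$, or conjugate to ${\rm PSL}_2(\F_{q_0})$ or ${\rm PGL}_2(\F_{q_0})$ for a subfield $\F_{q_0}$. In the first two cases, the elements of order $>2$ fix at most two points altogether. In the next three, no element has order $\geq6$. If $q_0<q$, the stabilizers of points inside, resp.\ outside, $\mathbb P^1(\F_{q_0})$ have order dividing $q_0(q_0-1)$, resp.\ $q_0+1$, which forces $|\overline\Delta|\leq2$. So $q_0=q$.

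For ${\rm PSU}_3$, the set $\mathcal P$ consists of the isotropic points of the hermitian plane. By Mitchell \cite{Mi}, a proper subgroup fixes a point of the plane, or stabilizes a triangle (defined over $\F_{q^2}$ or $\F_{q^6}$) or a conic, or lies in some ${\rm PGU}_3(\F_{q_0})$ with $q\geq q_0^3$, or in a Hessian group, ${\rm PSL}_2(\F_7)$, $A_6.2$ or $A_7$. Except in the first case, no element has order dividing $q^2-1$ and exceeding $2(q+1)$. Finally, $\overline\Delta$ fixes just one non-isotropic point, and its two isotropic fixed points lie on the polar line of that point. So if $L$ fixed a non-isotropic point, $\mathcal P$ would lie on a line. Hence $L=\overline G$.
\end{proof}

\subsection{The building}

\begin{proposition}\label{group}
Let $K\subset G(\Q_p)$ be compact open. Suppose that, for all $g\in G(\Q_p)$, the image of $B(\Q_p)\cap gKg^{-1}$ in $T(\Q_p)$ contains $\Delta$. Then $K$ contains a conjugate of $\rho(I_1^+)\Delta$.
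\end{proposition}

\begin{proof}
Since $G(\Q_p)=\rho(G_{\rm sc}(\Q_p))T(\Q_p)$, the closed subgroup $H=\rho(G_1(\Q_p))\Delta$ is normal, and all conjugates of $\Delta$ are conjugate under $\rho(G_1(\Q_p))$. The group $H$ acts on the building $\mathcal B$ of $G_1$, preserving types. The stabilizer in $H$ of the alcove $\mathfrak a$ of $I_1$ is $\rho(I_1^+)\rtimes\Delta'$, where $\Delta'\subset T_0$ is finite of order prime to $p$.

Any conjugate of $\Delta$ which fixes $\mathfrak a$ is conjugate to $\Delta$ under $\rho(I_1^+)$. Indeed, by Schur--Zassenhaus we may move it into $\Delta'$. By Lemma \ref{roots}, the connected centralizer of $\Delta$ in $G_1$ is the maximal torus. So the resulting group is a Weyl conjugate of $\Delta$, and equals $\Delta$.

\smallskip
\noindent\emph{Step 1: every alcove is fixed by a conjugate of $\Delta$ contained in $K$.} For every Borel subgroup $B'$, the group $K\cap B'(\Q_p)$ contains a conjugate of $\Delta$. This follows from the hypothesis by Schur--Zassenhaus, since two lifts of $\Delta$ to $B(\Q_p)$ are conjugate under $U(\Q_p)$.

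Let $x\in\mathcal B$ be fixed by $K$, and let $y\neq x$ be an interior point of the given alcove. Extend the segment from $x$ to $y$ to a ray. Its point at infinity is fixed by some Borel subgroup $B'$. Then $K\cap B'(\Q_p)$ fixes the ray, hence $y$, hence the alcove.

\smallskip
\noindent\emph{Step 2: panels.} Replace $K$ by $K\cap H$, which preserves the conclusion of Step 1. Let $Q$ be a Sylow pro-$p$ subgroup of $K$. The number of alcoves whose closure contains $x$ is prime to $p$, so $Q$ fixes one of them. After conjugation, this alcove is $\mathfrak a$ and $\Delta\subset K$. Then $Q=K\cap\rho(I_1^+)$, and $\Delta$ normalizes $Q$.

Let $\mathfrak f$ be a facet of $\mathfrak a$ of codimension one. Its stabilizer in $H$ permutes the alcoves adjacent to $\mathfrak f$ transitively, through ${\rm PGL}_2(\F_q)$ or ${\rm PGU}_3(\F_q)$ for some power $q$ of $p$. In the first case the image of $\Delta$ has order $\geq6$, by Lemma \ref{roots}. In the second case it meets ${\rm PSU}_3(\F_q)$ in a group of order at least $(q^2-1)/de$, where $d=\gcd(3,q+1)$. This exceeds $2(q+1)$, since $q-1\geq6e$, with strict inequality if $d=3$.

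By Step 1 and Lemma \ref{rankone}, the image of the stabilizer $K_{\mathfrak f}$ contains a Sylow $p$-subgroup of this finite group. As $Q$ is a Sylow subgroup of $K_{\mathfrak f}$, it maps onto the unipotent group $\overline U_{\mathfrak f}$ which fixes $\mathfrak a$.

\smallskip
\noindent\emph{Step 3: generation.} Let $V_{\mathfrak f}$ be the abelianization of $\overline U_{\mathfrak f}$. The characters of $\Delta$ on $V_{\mathfrak f}\otimes_{\F_p}k$ are the gradients of the absolute simple affine roots which vanish on $\mathfrak f$. By Lemma \ref{roots}, the semisimple $\F_p[\Delta]$-modules $V_{\mathfrak f}$ pairwise have no constituent in common. Since $Q$ maps onto each of them, it maps onto $\bigoplus_{\mathfrak f}V_{\mathfrak f}$.

This sum is the Frattini quotient of $I_1^+$, cf.\ \cite{Lo}; we recall why. Filter $I_1^+$ by the height of absolute affine roots. After tensoring with $k$, the graded Lie algebra is $\mathfrak u\oplus t\mathfrak g[t]$, where $\mathfrak g={\rm Lie}\,\CG_{1,k}$ and $\mathfrak u$ is the nilradical of a Borel subalgebra. The coroots span the Cartan subalgebra of $\mathfrak g$, and the non-zero Chevalley constants are prime to $p$. So this algebra is generated by its part of height one, which is $\bigoplus V_{\mathfrak f}\otimes k$. Hence $Q=\rho(I_1^+)$.
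\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{ssunip}, Theorem \ref{borel} applies to every $\tau$ in the inertia group $\CI_F$, which has index $e$ in $\CI$. Norm maps of tori over finite fields are surjective, so the $r_\nu(\CI)$ with $\nu\in\{\mu\}$ generate the image of $\CT_\Lambda(\F_p)$ modulo $p$. Hence the closed subgroup of $T_0$ generated by the $r_\nu(\CI_F)$ contains $\Delta$. Now apply Proposition \ref{group}. If $e=1$, then $\rho(I_1^+)\Delta$ contains $\rho(I_1)$.
\end{proof}

\begin{remark}\label{five}
The subgroup $S_4\subset{\rm PGL}_2(\F_5)$ is transitive on $\mathbb P^1(\F_5)$, with split tori as stabilizers. Its preimage in ${\rm GL}_2(\Z_5)$ satisfies the conclusion of Theorem \ref{borel} for all $\tau$, but contains no conjugate of $\rho(I_1^+)$. So for $p=5$ the principal series do not suffice.
\end{remark}

\section{Proof of Theorem \ref{main1}}\label{s:conv}

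By Theorem \ref{main2} with $e=1$ and Lemma \ref{ssunip}, it remains to prove the following.

\begin{proposition}\label{conv}
Assume $p\nmid|\pi_1(G_{\rm der})|$. Let $K\supset\rho(I_1)$ be compact open, and let $\tau\in\CI$. Then $\tau$ acts unipotently on all $H^i_c(\Sh_{KK^p})$ if and only if $r_\mu(\tau)\in K$.
\end{proposition}

Let $J=\rho(\CG_1(\Z_p))=K_0\cap\rho(G_1(\Q_p))$. The group $r_\mu(\CI)$ commutes with $T$ and with $G_2$. So it is central in $G(\Q_p)/\rho(G_1(\Q_p))$, and in $K_0/J$.

\begin{lemma}\label{lift}
Let $F/\breve\Q_p$ be finite, and let $z\in Y(\overline F)$ lie over a point of $\CS(O_F)$. Then $\tau(z)\in z\,r_\mu(\tau)J$ for all $\tau\in\Gal(\overline F/F)$.
\end{lemma}

\begin{proof}
Let $\widetilde G=G_1\rtimes{\rm Res}_{E/\Q_p}\mathbb G_m$, where the torus acts through $N_{E/\Q_p}\circ\mu$. The map $\widetilde G\to G$ has central kernel and normal image, and $\mu$ lifts to the tautological cocharacter $\tilde\mu$ of the torus. The flag varieties of $\mu$ and $\tilde\mu$ coincide. By \cite[6.5]{Ko}, $B(\widetilde G,\tilde\mu^{-1})\to B(G,\mu^{-1})$ is bijective.

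The representation $\Gal(\overline F/F)\to K_0$ defined by $z$ is crystalline. It is given by a weakly admissible pair, consisting of an element of a class in $B(G,\mu^{-1})$ and a filtration of type $\mu^{-1}$. So this pair lifts to $\widetilde G$. The lift is weakly admissible, as this can be tested in the adjoint group and in the abelianization, cf.\ \cite[Ch.~IX]{DOR}. By \cite{CF} and \cite[Prop.~1.20]{RZ2}, it comes from a crystalline representation into $\widetilde G(\Q_p)$, whose image in $G(\Q_p)$ is conjugate to the given representation.

The projection of this lift to $E^\times$ is a crystalline character of inertia. It is therefore determined by its Hodge type, and is the character used to define $r_\mu$. This proves the claim modulo $\rho(G_1(\Q_p))$, and hence modulo $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
Let $I\subset K_0$ be an Iwahori subgroup containing $T_0$, with $I\cap J=\rho(I_1)$. Choose $n\geq1$ with $K(n)\subset K$, and set
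\[
K'=\rho(I_1)K(n)=I\cap JK(n)\subset K .
\]
Twist the Galois cover $Y/JK(n)\to Y/K_0$ by the central character $r_\mu^{-1}$. By Lemma \ref{lift}, the twisted cover splits over every point of $\CS(O_F)$, for all $F$. A finite \'etale cover of a dense open subset of an excellent regular scheme extends to an \'etale cover if it does so on the normalization of every curve \cite[Prop.~4.1]{KS}. So the twisted cover extends to a finite \'etale cover of $\CS$.

The Kisin--Pappas model $\CS_I$ of $Y/I$ is normal and maps to $\CS$, cf.\ \cite[\S4]{PR2}. Hence the corresponding twist of $Y/K'$ extends to a finite \'etale cover of $\CS_I$. By \cite[Cor.~0.5]{KP}, inertia acts unipotently on the stalks of the nearby cycles of $\CS_I$, and so of this cover. Let $s=r_\mu(\tau)$. By the theorem of Lan and Stroh, $\tau s$ acts unipotently on $H^i_c(Y/K')$. If $s\in K$, it follows that $\tau$ acts unipotently on $H^i_c(Y/K)$. The groups $K^p(N)$ are cofinal, so this proves one direction.

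Conversely, $s^{-1}$ is the semisimple part of $\tau$ on $H^i_c(Y/K')$. So if $\tau$ is unipotent on the subspace $H^i_c(Y/K)$, then $s$ acts trivially on it. The group $K''$ generated by $K$ and $s$ is compact. Indeed, a fixed point of $K$ in $\mathcal B$ lies in the closure of $\mathfrak a$, so it is fixed by $s$; and $s$ is central modulo $\rho(G_1(\Q_p))$. Thus $Y/K\to Y/K''$ is a finite \'etale map of degree $[K'':K]$ which induces an isomorphism on cohomology. The Euler characteristic of a Shimura variety is non-zero \cite{Ha}, so $K''=K$.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{s:LM}

We now use the notation of \cite[\S2]{HPR}. Thus $G$ is a tamely ramified group over a $p$-adic field $F$, with $p$ arbitrary. Write $X=X_{\{\mu\}}$, and $\mathfrak A$ for the admissible locus. We identify the generic fibers of $\mathbb M$ and $\Mloc$ with $X$, and their geometric special fibers with $\mathfrak A$. It suffices to show that the identity of $X$ extends to an isomorphism. This can be checked over $O_{\breve E}$, over which we now work. Both schemes are normal, as their special fibers are reduced.

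Let $S$ be a maximal $\breve F$-split torus of $G_{\rm sc}$ whose apartment contains the facet of $\CG$. It extends to a split torus in the parahoric group scheme $\CG_{\rm sc}$, which acts on both models. Let $T$ be the centralizer of $S$ in the $z$-extension used to define $\Mloc$, and $W_0$ the relative Weyl group. Choose a Borel subgroup over $\breve F$ containing $T$, and take $\mu$ dominant. The fixed points of $S$ in $X$ are the $T$-fixed points $x_\nu$, $\nu\in\{\mu\}$. Write $\bar\nu$ for the image of $\nu$ in the inertia coinvariants of $X_*(T)$. We use three known facts.
\begin{enumerate}
\item[(L1)] $S$ has finitely many fixed points in $\mathfrak A$. The irreducible components of $\mathfrak A$ are the closures of the open $\CG_{{\rm sc},k}$-orbits $\mathcal O_w$ of the fixed points $t^{w\bar\mu}$, $w\in W_0$.
\item[(L2)] In $\Mloc$, the point $x_\nu$ specializes to $t^{\bar\nu}$, cf.\ \cite[\S9]{PZ}.
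\item[(L3)] $H^i(\mathfrak A,\mathcal O)=0$ for $i>0$. Indeed, Schubert varieties have rational singularities and are compatibly Frobenius split \cite[Thm.~8.4]{PR1}. So they are acyclic, and intersections of unions of them are reduced and connected. Now use Mayer--Vietoris.
\end{enumerate}

\begin{lemma}\label{val}
For $w\in W_0$, the point $x_{w\mu}$ specializes to $t^{w\bar\mu}$ in $\mathbb M$ as well. The orbit $\mathcal O_w$ defines the same valuation of $\breve E(X)$ in both models.
\end{lemma}

\begin{proof}
The scheme $\mathbb M$ is smooth along $\mathcal O_w$. So the isolated fixed point $t^{w\bar\mu}$ lifts to an $S$-fixed section, with generic point some $x_\nu$. The weights of $S$ on the tangent space are constant along this section. By (L2), they are the weights at $x_{w\mu}$, which all have the same sign with respect to the $w$-conjugate of the Borel subgroup. An absolute root has the same sign as its restriction to $S$, and only one $T$-fixed point has all its tangent roots of this sign. So $\nu=w\mu$.

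In both models, the orbit map $g\mapsto gx_{w\mu}$ therefore takes the generic point of $\CG_{{\rm sc},k}$ to the generic point of $\mathcal O_w$. So both valuations are restrictions of the same valuation of $\breve E(G_{\rm sc})$.
\end{proof}

Let $\mathcal L$ be an ample line bundle on $\mathbb M$. By (L3) and Grothendieck's existence theorem, its restriction to $\mathfrak A$ lifts to an ample line bundle $\mathcal L'$ on $\Mloc$. After passing to a power, both are $S$-linearized \cite[Thm.~1.6]{Su}.

\begin{lemma}\label{bundle}
The restrictions of $\mathcal L$ and $\mathcal L'$ to $X$ are isomorphic.
\end{lemma}

\begin{proof}
Geometrically, $X$ is a product of flag varieties $X_\alpha$ of Picard rank one, indexed by the set $\Pi$ of simple absolute roots with $\langle\alpha,\mu\rangle=1$. Let $d_\alpha=\dim X_\alpha$. The two bundles correspond to weights $\sum a_\alpha\varpi_\alpha$ and $\sum a'_\alpha\varpi_\alpha$, where the $\varpi_\alpha$ are fundamental weights and the coefficients are positive. Partition $\Pi$ into \emph{blocks}, its intersections with the orbits of $\Gal(\overline F/\breve F)$. On a block, $d_\alpha$, $\alpha|_S$ and $\varpi_\alpha|_S$ are constant. The weights $\varpi_\alpha|_S$ of distinct blocks are linearly independent.

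First, $a'_\alpha$ is constant on each block. Indeed, by (L2) the points $x_{\mu-\alpha^\vee}$, for $\alpha$ in a block, have the same specialization in $\Mloc$. So $S$ acts on the fibers of $\mathcal L'$ at these points by the same character. This character differs from the one at $x_\mu$ by $\pm a'_\alpha\,\alpha|_S$, with a fixed sign.

Second, the two linearizations differ on $\mathfrak A$ by a character. By Lemma \ref{val}, the weight $w\sum(a_\alpha-a'_\alpha)\varpi_\alpha|_S$ is then independent of $w\in W_0$, so it is zero. Hence $a_\alpha$ and $a'_\alpha$ have the same sum over each block.

Third, the two bundles have the same degree, by flatness. This means $\prod a_\alpha^{d_\alpha}=\prod(a'_\alpha)^{d_\alpha}$. So equality holds in the inequality of arithmetic and geometric means on every block, and $a_\alpha=a'_\alpha$ for all $\alpha$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main3}]
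By Lemma \ref{bundle}, $\mathcal L$ and $\mathcal L'$ define two semipositive metrics on one ample line bundle over the Berkovich space of $X$. The Monge--Amp\`ere measure of such a metric is the sum, over the components of the reduced special fiber $\mathfrak A$, of the degree of the component times the Dirac mass at its valuation. The degrees agree by the choice of $\mathcal L'$, and the valuations agree by Lemma \ref{val}. By Yuan and Zhang \cite[Cor.~2.2]{YZ}, two semipositive metrics on an ample line bundle with the same measure differ by a constant factor.

Evaluating at one of these valuations, we see that the factor lies in $|\breve E^\times|$. After rescaling the isomorphism of Lemma \ref{bundle}, the metrics are equal. As the special fibers are reduced, $H^0(\mathbb M,\mathcal L^m)$ and $H^0(\Mloc,\mathcal L'^m)$ are both the unit ball for the supremum norm on $H^0(X,\mathcal L^m)$. So the two graded rings coincide, and $\mathbb M=\Mloc$.
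\end{proof}

\end{document}
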